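# Gradient versus band width at the edge of a random quasi 1D Hamiltonian. Painlevé at both ends.

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaussian band matrices of width $b$, whose parameters change over $bd$ sites, are studied near the local edge of the spectrum. We prove that the averaged local density of states has a scaling limit for every ratio $d/b$. For $d\ll b$ it is given by the tritronquée solution of Painlevé I, as predicted from the planar Dyson equation. This prediction fails at $d\sim b$. For Hermitian matrices the limit is invariant under the exchange of the suitably normalized parameters $1/d$ and $1/b$. The duality follows from an identity between the mean energy of a driven oscillator and a product of two Virasoro conformal blocks.

---

**1.** A band matrix with slowly varying parameters models a disordered wire that is not uniform along its length. Two effects round its local spectral edge: the gradient $1/d$ and the inverse band width $1/b$. They have been treated separately.

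Silvestrov [1] kept only planar graphs and reduced the Dyson equation at the edge to Painlevé I. He argued by power counting that this is legitimate for $d\ll b$. For a uniform band the edge scale $b^{-4/5}$ was found in [1,2] and established by Sodin [3]. Liu and Zou [4] treat general variance profiles with constant row sums, for which the edge does not move along the wire. Fyodorov and Le Doussal [5] solved the uniform $N$-channel white-noise operator (see also [6]). They found the same Painlevé transcendent as in [1] and conjectured it for uniform Hermitian band matrices. The Painlevé series also appears twice in combinatorics, for labelled one-face maps [7] and for the centre of mass of labelled trees [8].

Here we keep both effects, to all orders, for the random matrix itself. We show that the two appearances of Painlevé I are the ends of a single self-dual family.

Let $H_{ij}=h(i)\delta_{ij}+V_{ij}$ for $|i|,|j|\le bd$, extended by zero to $\mathbb Z$. The matrix $V$ is centred Gaussian, with
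$$\overline{V_{ij}V_{mn}}=S_{ij}(\delta_{in}\delta_{jm}+\vartheta\,\delta_{im}\delta_{jn}),\qquad S_{ij}=S_{ji}=p(i-j)+R_{ij}.\tag{1}$$
Here $\vartheta=0$ for Hermitian and $\vartheta=1$ for real symmetric matrices. The profile $p$ is an even probability distribution with
$$\frac cb\,\mathbf 1_{|i|\le cb}\le p(i)\le\frac Cb\,\mathbf 1_{|i|\le Cb},\qquad \sum_i i^2p(i)=2Bb^2 .\tag{2}$$
We assume that $R_{ij}=0$ for $|i-j|>Cb$ and that, for some $0\le\gamma\le C$,
$$|h(i)|+b|R_{ij}|\le C\,\frac{|i|+b}{bd},\qquad \Big|h(i)+\sum_jR_{ij}-\frac{\gamma i}{bd}\Big|\le C\Big(\frac{i^2}{b^2d^2}+\frac1d\Big).\tag{3}$$
Positive constants $c,C$ are independent of $b$ and $d$. These conditions allow the diagonal, the strength and the width of the band to be smooth functions of $i/bd$. Near the origin the local edge lies at $2+\gamma i/bd$.

**2.** Let $\mu$ be the averaged spectral measure of $H$ at site $0$, so that $\overline{(E-H)^{-1}_{00}}=\int\mu(dE')/(E-E')$. Put
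$$\delta=\max\Big(\frac1b,\frac1d\Big),\qquad u=\frac{\gamma\sqrt B}{\delta\,d},\qquad v=\frac1{6\sqrt B\,\delta\,b},\qquad \rho^{b,d}(I)=\delta^{-6/5}\mu(2+\delta^{4/5}I).\tag{4}$$
We let $b,d\to\infty$ in any way such that $u$ and $v$ converge, and use the same letters for their limits.

A *one-face map* is a gluing in pairs of the sides of a polygon with a distinguished corner, the root. Its *genus* $s$ will mean the number of independent cycles of the glued graph. For $\vartheta=0$ only orientable gluings are allowed, and $s$ is even.

Let $\mathcal M_{sj}$ consist of the maps of genus $s$ rooted at a leaf, with $j$ further leaves and all other vertices of degree three. Give the vertices real coordinates $x_\alpha$, with the root at $0$. Set $D(x)=e^{-k|x|}/2k$, where $k^2=2\sqrt\varepsilon$. Define $c_{00}=-1$ and, for $r=s+j\ge1$,
$$c_{sj}\,\varepsilon^{1/2-5r/4}=6^s\sum_{\mathcal M_{sj}}\int\prod_{\text{edges}}D(x_\alpha-x_\beta)\prod_{\text{non-root leaves}}x_\alpha\prod_{\alpha\ne\text{root}}dx_\alpha .\tag{5}$$
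The power of $\varepsilon$ follows by scaling. Finally, let
$$K(T)=\sum_{s,j\ge0}c_{sj}\,v^su^j\,\frac{T^{5r/4-3/2}}{\Gamma(5r/4-1/2)} .\tag{6}$$

**Theorem 1.** *For both ensembles, (6) converges for all $T>0$ and equals $\int e^{T\lambda}\rho_{u,v}(d\lambda)$ for a unique positive measure $\rho_{u,v}$. The measures $\rho^{b,d}$ converge vaguely to $\rho_{u,v}$, and their Laplace transforms converge to $K$. For $v=0<u$ the limit has density $-\pi^{-1}\operatorname{Im}y(\lambda+i0)$, where $y$ is the tritronquée solution*
$$u^2y''+y^2=\varepsilon,\qquad y\sim-\sqrt\varepsilon\quad\text{for }-\tfrac{2\pi}5<\arg\varepsilon<\tfrac{6\pi}5 .\tag{7}$$

**Theorem 2 (duality).** *For Hermitian matrices $c_{sj}=c_{js}$ for all $s,j$. Hence*
$$\rho_{u,v}=\rho_{v,u}.\tag{8}$$

**Theorem 3.** *Let $(u,v)\ne(0,0)$. For real symmetric matrices, $\rho_{u,v}$ is a rescaled tritronquée law if and only if $v=0$. For Hermitian matrices this holds if and only if $uv=0$.*

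Thus the shape of the edge depends only on $v/u=d/(6\gamma Bb)$. In the Hermitian case it is unchanged when this ratio is inverted.

Theorem 2 is the main result. Its special case $u=0$ gives the law conjectured in [5], for the Gaussian ensemble (1). The corresponding identity $c_{s0}=c_{0s}$ can also be extracted from [7]. We know of no earlier treatment of the mixed coefficients or of the regime $d\sim b$.

**3.** We first prove the convergence in Theorem 1. The reduction to skeleton graphs is of the kind used in [2,3,7]. What we need in addition is a bound that can be summed over both the genus and the order in the gradient.

*Skeletons.* By Wick's theorem, $\overline{(H^n)_{00}}$ is a sum over one-face maps with integer indices at the vertices. Each edge carries $p$ or $R$, and factors $h$ are inserted in the corners. Draw the root and each $h$-insertion as a pendant edge with equal indices at its ends. Call the $R$-edges and the $h$-insertions *marks*.

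Let $a_{sj}(t)$ be the contribution of genus $s$ with $j$ marks to $\overline{(e^{tH})_{00}}$. For $E>2$ put $A_{sj}(E)=\int_0^\infty e^{-Et}a_{sj}(t)\,dt$. Write $A^+_{sj}$ for the same quantity computed with $|R|$ and $|h|$.

Delete all pendant trees of $p$-edges. Since $\sum p=1$, summing over them replaces the factor $1/E$ in each corner by $g=(E-\sqrt{E^2-4})/2$. Next replace each maximal chain of $p$-edges through vertices of degree two by a single *line*. In the resulting skeleton the root has weight $g$, the marks have weights $g^2R$ and $gh$, and a line has weight
$$D_b=\sum_{l\ge1}g^{2l}p^{*l}.$$

Let $r=s+j\ge1$, and suppose that $j'$ marks are not pendant. There are then $j-j'+1$ leaves. Each vertex of degree two touches a mark or the root edge, so there are at most $j+j'+1$ such vertices. Euler's relation $\sum(\deg-2)=2s-2$ leaves room for at most $2s+j-j'-1$ vertices of higher degree. The number $e$ of lines therefore satisfies
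$$e\le3s+2j-j'-1.\tag{9}$$
Call a skeleton *leading* if $j'=0$ and equality holds. Leading skeletons are exactly the maps of $\mathcal M_{sj}$ with the root edge attached at the root and one pendant mark attached at each other leaf.

*Bounds.* Put $\kappa^2=1-g^2$. By (2),
$$|\hat p(\theta)|\le1-c\min(1,b^2\theta^2),\qquad \int_{-\pi}^{\pi}\hat p^2\,d\theta\le C/b,\qquad \sum_ip(i)e^{\theta i}\le e^{Cb^2\theta^2}.$$
Separating the term $l=1$ and using Fourier inversion gives the first of the following bounds. Summing a geometric series gives the second:
$$\max_iD_b(i)\le\frac{Cg^2}{b\kappa},\qquad\sum_iD_b(i)\,e^{c\kappa|i|/b}\le\frac{Cg^2}{\kappa^2}.\tag{10}$$

Choose a spanning tree of the skeleton. Let $\ell$ be $b$ plus the sum of the absolute index differences along its edges. By (3), each mark supplies a factor $C\ell/bd$, and an $R$-edge also carries the kernel $b^{-1}\mathbf 1_{|i-i'|\le Cb}$. We use
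$$\ell^j\le j!\,(b/c\kappa)^je^{c\kappa\ell/b}.$$
Bound the $s$ edges outside the tree by their maxima, and sum along the tree with (10). At most $j'$ of those $s$ edges are marks. The total power of $g$ is at least $r$. The skeleton thus contributes at most
$$C^rj!\,g^r\kappa^{-2e}(\kappa/b)^s\kappa^{-j'}(\kappa d)^{-j}\le C^rj!\,(g\delta)^r\kappa^{2-5r}.\tag{11}$$
By (9), a non-leading skeleton gains at least one further factor $\kappa$.

The number of one-face maps with $n$ edges and genus $s$ is at most $C^nn^s$. Indeed, for an $n\times n$ GOE matrix with unit off-diagonal variance, each such map contributes $n^{n+1-s}$ to the mean trace of the $2n$-th power. That trace is at most $C^nn^{n+1}$, by the standard norm bound.

A skeleton has at most $3r$ edges, and apart from the root edge each is of one of three types. Hence
$$A^+_{sj}(E)\le(Crg\delta)^r\kappa^{2-5r}\qquad(E>2,\ r\ge1).\tag{12}$$

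*The limit of one term.* Set $E=2+\delta^{4/5}\varepsilon$ with $\varepsilon>0$. Put $x=i\,\Delta x$, where $\Delta x=\delta^{1/5}/(b\sqrt B)=6v\delta^{6/5}$. Then $\kappa^2\sim\delta^{2/5}k^2$ and $\hat p=1-Bb^2\theta^2+O(b^4\theta^4)$. Dominated convergence in the Fourier integral gives
$$\delta^{2/5}D_b(i)/\Delta x-D(x)\to0$$
uniformly in $i$. By (3), the two kinds of pendant mark add up to
$$gh(i)+g^2\sum_{i'}R_{ii'}=\delta^{4/5}\big[ux+o(1)(1+x^2)\big].$$

The exponential bound in (10) lets us pass from sums to integrals. A leading skeleton carries the factor
$$\delta^{-2e/5}(\Delta x)^s\delta^{4j/5}=\delta^{2/5}(6v)^s,$$
and the other skeletons are $o(\delta^{2/5})$. Therefore
$$\delta^{-2/5}A_{sj}(2+\delta^{4/5}\varepsilon)\to c_{sj}v^su^j\varepsilon^{1/2-5r/4}.\tag{13}$$
Taking $b=d$ and $\gamma=1$ in (12) and (13) also gives $|c_{sj}|\le(Cr)^r$. Hence (6) converges.

*Summation.* The Laplace transform of $\rho^{b,d}$ is $\sum k_{sj}(T)$, where
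$$k_{sj}(T)=\delta^{-6/5}e^{-2t}a_{sj}(t),\qquad t=\delta^{-4/5}T.$$
The term $k_{00}$ comes from the semicircle and tends to $T^{-3/2}/2\sqrt\pi$. For $r\ge1$ the left side of (13) is $\int_0^\infty e^{-\varepsilon T}k_{sj}\,dT$, and (12) bounds the same integral of $|k_{sj}|$. So each $k_{sj}$ converges, as a distribution, to its term in (6).

Fix $T_0$ and put $t_0=\delta^{-4/5}T_0$. Choosing $E=2+r/t_0$, we get
$$\int_0^{T_0}|k_{sj}|\,dT\le e^r\delta^{-2/5}A^+_{sj}(2+r/t_0).$$
If $r\le t_0$, then $\kappa^4\ge cr/t_0$, and the right side is at most $C(T_0)^rr^{-r/4}$. If $r>t_0$, then $\kappa\ge c$ and $g\le t_0/r$, and it is at most $\delta^{-2/5}(CT_0\delta^{1/5})^r$. Both bounds are summable over $s,j$, uniformly for small $\delta$.

Thus the Laplace transforms converge to $K$ as distributions. They are convex functions, so they converge pointwise. The continuity theorem for Laplace transforms now gives the existence and uniqueness of $\rho_{u,v}$ and the vague convergence.

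**4.** We next recover the Green function. For $\operatorname{Im}\varepsilon>0$ define
$$y(\varepsilon)=\int e^{-\varepsilon T}K(T)\,dT$$
along the path $0\to T_0\to T_0-i\infty$, taking the finite part at $0$. Since $|K(T)|\le K(\operatorname{Re}T)$, the integral converges and does not depend on $T_0$. By Fubini's theorem,
$$y(\varepsilon)=\text{real constant}+\int\Big[\frac1{\varepsilon-\lambda}-\int_0^1e^{T\lambda}dT\Big]\rho_{u,v}(d\lambda).\tag{14}$$

Take $|\varepsilon|\ge1$ and $T_0=1/|\varepsilon|$. On the path, the remainder of (6) after the terms with $r<n$ is at most
$$C^nn^{-n/4}|T|^{5n/4-3/2}(1+|\varepsilon T|^{3/2}).$$
For $|T|\le cn^{1/5}$ this follows by summing the tail. For larger $|T|$ it bounds $K$ and the partial sum separately. Integration gives, in every closed subsector of $0<\arg\varepsilon<\pi$,
$$\Big|y(\varepsilon)-\sum_{r<n}c_{sj}v^su^j\varepsilon^{1/2-5r/4}\Big|\le C^nn!\,|\varepsilon|^{1/2-5n/4}.\tag{15}$$

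In the variable $\varepsilon^{5/4}$ the sector has opening greater than $\pi$. By Watson's theorem [9], a function with such estimates in such a sector is determined by its series. The estimates survive multiplication and differentiation. So $y$ obeys any polynomial differential equation that its series obeys.

For $v=0$ only trees remain in (5). Put the root at $x$ and call the sum over trees $y+\sqrt\varepsilon$. Cutting the root edge gives
$$y+\sqrt\varepsilon=D*\big[ux+(y+\sqrt\varepsilon)^2\big],\qquad\text{that is,}\qquad \partial_x^2y+y^2=\varepsilon-ux.$$
The solution in powers of $u$ with polynomial coefficients is unique, so it depends only on $\varepsilon-ux$. This gives the equation in (7).

The only solution with $y\sim-\sqrt\varepsilon$ throughout the upper half plane is the tritronquée [10]. Its poles are double, so (14) excludes them from the real axis. Stieltjes inversion completes the proof of Theorem 1.

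**5.** Theorem 2 is an identity between coefficients, and in Sections 5–7 all series are formal. We first rewrite (5) as matrix quantum mechanics.

Let $U(q,\tau)$ be analytic, with a nondegenerate local minimum $q_*(\tau)$. Consider an $N\times N$ Hermitian matrix $\Phi(x)$ with action
$$\frac1\hbar\int\operatorname{tr}\Big[\tfrac14\Phi'^2+U(\Phi,\tau+Fx)\Big]dx.\tag{16}$$
Expand in $\Phi-q_*(\tau)$ and in $Fx$, and define
$$\Psi=\hbar\,\big\langle\operatorname{tr}\partial_\tau U(\Phi(0),\tau)\big\rangle,\qquad a=N\hbar,\qquad Y(a;\hbar,F)=\partial_a\Psi .\tag{17}$$
A connected ribbon graph with $f$ faces on a surface of Euler characteristic $2-s$ carries the factor $a^f\hbar^s$. Hence $Y$ is a power series in $a,\hbar^2,F^2$, where evenness in $F$ comes from $x\to-x$. Each coefficient is a polynomial in $U_{qq}^{-1/2}$ and finitely many Taylor coefficients of $U$ at $(q_*,\tau)$.

Take $U=q^3+\tau q$ with $\tau=-3\varepsilon$. Substitute
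$$x\to x/\sqrt6,\qquad \Phi=\sqrt\varepsilon-\phi,\qquad \hbar=3\sqrt6\,v,\qquad F=3\sqrt6\,u.$$
Up to a constant, the action becomes
$$\frac1{6v}\int\operatorname{tr}\Big[\tfrac12\phi'^2+\sqrt\varepsilon\,\phi^2-\tfrac13\phi^3-ux\phi\Big]dx .$$
Its propagator is $6vD$. The part of $\langle\operatorname{tr}\phi\rangle$ linear in $N$ consists of the orientable graphs in (5). Thus
$$Y(0;\hbar,F)=-\sum c_{sj}v^su^j\varepsilon^{1/2-5r/4}.\tag{18}$$
It suffices to prove, for the cubic potential, that
$$Y(a;\hbar,F)=Y(a;F,\hbar).\tag{19}$$

We use the free-fermion reduction of [11]. Let $\hat H=-\hbar^2\partial_q^2+U(q,\tau+Fx)$. Keep $F/\hbar$ fixed and put $q=q_*+\sqrt\hbar\,\zeta$. After the scalar $U(q_*,\tau+Fx)$ is removed, the equations $\hbar\partial_x\psi=\pm\hat H\psi$ describe a perturbed oscillator of some frequency $\omega$. The perturbation is a series in $\sqrt\hbar$ with coefficients polynomial in $\zeta$ and $x$.

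For each $n$ there are solutions $\psi_n^\pm$ starting from the $n$-th level. They have the form $e^{\pm(n+1/2)\omega x}$ times a Gaussian times a series of the same kind. They are unique up to constant factors. Indeed, at each order the component along a level $l\ne n$ is found by inverting $\partial_x\mp(l-n)\omega$ on polynomials. Only the component along level $n$ has an integration constant.

The pairing $\int\psi_l^+\psi_n^-dq$ is independent of $x$. Order by order it is also $e^{(l-n)\omega x}$ times a polynomial. It therefore vanishes for $l\ne n$.

By the Feynman–Kac formula, the average in (17) is a normalized matrix element between the two matrix-model solutions that start from the ground state. At each order they are obtained by evolving from $x=\pm L$, normalizing, and letting $L\to\infty$; the oscillator gap ensures convergence. Multiplication by the Vandermonde determinant turns them into free-fermion solutions. By uniqueness these are the Slater determinants of $\psi_0^\pm,\dots,\psi_{N-1}^\pm$.

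So $\Psi/\hbar$ is a sum over the first $N$ levels. Introduce the averaging operator and the series
$$M_\hbar f(a)=\frac1\hbar\int_{a-\hbar/2}^{a+\hbar/2}f(a')\,da',\qquad X=M_\hbar Y .$$
Subtracting the sums for $N=n+1$ and $N=n$, we obtain
$$X\big((n+\tfrac12)\hbar\big)=\frac{\int\psi_n^+\,\partial_\tau U\,\psi_n^-\,dq}{\int\psi_n^+\psi_n^-\,dq}\bigg|_{x=0}.\tag{20}$$

**6.** We shall prove (19) first for a driven Morse potential,
$$U=z^{-2}-2mz^{-1}+\Lambda z,\qquad z=e^q,\quad\Lambda=-e^\tau .\tag{21}$$
The cubic will then be reached by a standard Painlevé coalescence (see [12]). In this section all parameters are generic, and $\partial=\partial_q$.

The equation $(\hat H+\eta^2)\varphi=\hbar F\Lambda\partial_\Lambda\varphi$ has a unique solution
$$\varphi(\eta;\hbar,F)=z^{-\eta/\hbar}\sum_{j,l\ge0}f_{jl}(\Lambda z)^jz^{-l},\qquad f_{00}=1.$$
Its coefficients obey
$$\hbar\big[\hbar(j-l)^2-2\eta(j-l)+Fj\big]f_{jl}=f_{j-1,l}-2mf_{j,l-1}+f_{j,l-2}.\tag{22}$$
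Put $\tilde\varphi=\varphi(\eta;-\hbar,F)$, and let $\langle O\rangle_\eta$ be the coefficient of $z^0$ in $\tilde\varphi\,O\varphi$. The operator $\hat H$ is symmetric for this pairing, and $\tilde\varphi$ solves the adjoint equation. Hence $\langle1\rangle_\eta=1$, and
$$\mathcal E(\eta):=\langle\hat H\rangle_\eta=-\eta^2+\hbar F\langle\Lambda\partial_\Lambda\rangle_\eta,\qquad \mathcal X(\eta):=\Lambda\partial_\Lambda\mathcal E=\langle\Lambda z\rangle_\eta .\tag{23}$$

Consider the Virasoro Verma module with central charge and highest weight
$$c_{\rm Vir}=1+\frac{6(\hbar+F)^2}{\hbar F},\qquad\Delta(\nu)=\frac{(\hbar+F)^2/4-\nu^2}{\hbar F}.$$
The Whittaker vectors [13] $|G\rangle=|\Delta\rangle+\dots$ and $\langle W|=\langle\Delta|+\dots$ are uniquely defined by
$$L_1|G\rangle=\frac{2m}{\hbar F}|G\rangle,\qquad L_2|G\rangle=-\frac1{\hbar F}|G\rangle,\qquad\langle W|L_{-1}=-\frac\Lambda{\hbar F}\langle W|,$$
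together with $L_n|G\rangle=0$ for $n\ge3$ and $\langle W|L_{-n}=0$ for $n\ge2$. The conformal block is
$$Z(\nu;\hbar,F)=\langle W|G\rangle=\sum_lZ_l\Lambda^l.$$
It depends on $\hbar,F$ only through $\hbar F$ and $(\hbar+F)^2$. Likewise $\tilde Z=Z(\nu;-\hbar,F)$ depends on them only through $\hbar F$ and $(\hbar-F)^2$. So both $Z$ and $\tilde Z$ are symmetric under $\hbar\leftrightarrow F$. Their central charges add up to 26, as in Liouville gravity.

**Lemma.**
$$\mathcal E(F/2+\nu)-\mathcal E(F/2-\nu)=-2F\nu\,Z\tilde Z.\tag{24}$$

*Proof.* Let $\mathcal V_\pm(z)$ be the degenerate primary field of weight $h_0=-\frac12-\frac{3F}{4\hbar}$ that maps weight $\Delta=\Delta(\nu)$ to $\Delta_\pm=\Delta(\nu\pm F/2)$. Normalize it by $\langle\Delta_\pm|\mathcal V_\pm|\Delta\rangle=z^{\Delta_\pm-\Delta-h_0}$. We use its standard properties [14]:
$$[L_n,\mathcal V_\pm]=z^n\big(\partial+(n+1)h_0\big)\mathcal V_\pm,\qquad \frac\hbar F\,\partial_z^2\mathcal V_\pm+{:}T(z)\mathcal V_\pm{:}=0,$$
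where $T(z)=\sum L_nz^{-n-2}$.

Between $\langle W|$ and $|G\rangle$ the second relation becomes (compare [15])
$$\Big[\frac\hbar F\partial(\partial-1)-2\partial+\Delta_\pm-h_0+\Lambda\partial_\Lambda-\frac U{\hbar F}\Big]\langle W|\mathcal V_\pm|G\rangle=0.$$
Removing the first derivative and comparing leading terms identifies
$$\varphi_\pm:=\varphi(F/2\pm\nu;\hbar,F)=z^{-1/2-F/\hbar}\langle W|\mathcal V_\pm(z)|G\rangle .\tag{25}$$

Put $\xi=\Lambda z$. The component $|\Delta\rangle$ of $|G\rangle$ contributes $z^{-F/2\hbar}\chi_\pm$ to (25), where
$$\hbar^2\partial^2\chi_\pm=(\xi+\nu^2)\chi_\pm,\qquad\chi_\pm=z^{\mp\nu/\hbar}\big(1+O(\xi)\big).\tag{26}$$
Their Wronskian is $\chi_-\partial\chi_+-\chi_+\partial\chi_-=-2\nu/\hbar$.

The higher components follow by repeated use of
$$\langle W|\mathcal V_\pm L_{-n}=z^{-n}\Big[-\frac\xi{\hbar F}\delta_{n1}-\partial+(n-1)h_0\Big]\langle W|\mathcal V_\pm .\tag{27}$$
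Eliminating second derivatives by (26), we get
$$\varphi_\pm=z^{-F/2\hbar}\sum_lz^{-l}\big[P_l(\xi)+Q_l(\xi)\partial\big]\chi_\pm .\tag{28}$$
The polynomials $P_l,Q_l$ are *the same for both signs*.

Give $\xi$ degree one and $\partial$ degree one half. The elimination does not raise the degree. At level $l$, degree $l$ is reached only by taking the $\xi$-term of (27) in every factor of $L_{-1}^l$. The monomial $L_{-1}^l$ is also the only one on which $\langle W|$ does not vanish. Consequently
$$P_l=Z_l\xi^l+\text{lower powers},\qquad\deg Q_l<l.$$
Replacing $\hbar$ by $-\hbar$ gives, with the analogous properties,
$$\tilde\varphi_\pm=z^{F/2\hbar}\sum_lz^{-l}\big[\tilde P_l+\tilde Q_l\partial\big]\chi_\mp .$$

On $(P_l+Q_l\partial)\chi_\pm$ the operator $\Lambda\partial_\Lambda$ acts as $\partial\pm\nu/\hbar$. By (26),
$$\partial(P_l+Q_l\partial)\chi_\pm=(P_l^*+Q_l^*\partial)\chi_\pm,\qquad \deg P_l^*\le l,\qquad Q_l^*=Z_l\xi^l+\text{lower powers}.$$
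When the two signs are subtracted, the functions $\chi_\pm$ survive only through their Wronskian:
$$\langle\Lambda\partial_\Lambda\rangle_{F/2+\nu}-\langle\Lambda\partial_\Lambda\rangle_{F/2-\nu}=\frac{2\nu}\hbar\Big(1-[z^0]\sum_{l,l'}z^{-l-l'}\big(\tilde P_{l'}Q_l^*-\tilde Q_{l'}P_l^*\big)\Big).$$
The constant term selects the coefficient of $\xi^{l+l'}$, which is $\tilde Z_{l'}Z_l$. The right side is therefore $(2\nu/\hbar)(1-Z\tilde Z)$. Substitution into (23) proves (24). ∎

As a check, (22) gives $\mathcal E=-\eta^2+m\Lambda/(\eta^2-\hbar^2/4)+\dots$, while $Z_1=-m/(\hbar^2F^2\Delta)$. To first order both sides of (24) equal
$$-2F\nu\Big[1+\frac{m\Lambda}{\prod_{\pm,\pm}(\nu\pm\hbar/2\pm F/2)}\Big].$$

**7.** We now connect the Lemma with the matrix model. We claim that for the potential (21), order by order in $\Lambda$,
$$X(a)=\mathcal X(m-a).\tag{29}$$

Take $\eta=m-(n+\frac12)\hbar$, and let $\mathcal L$ be the span of $e_l=z^{-\eta/\hbar-l}e^{-1/\hbar z}$ over integers $l\le n$. One has
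$$(\hat H|_{\Lambda=0}+\eta^2)e_l=-\hbar l(2\eta+\hbar l)e_l+2\hbar(l-n)e_{l+1},\qquad ze_l=e_{l-1}.$$
Thus $\mathcal L$ is invariant. The first operator is triangular and locally finite, and its zero eigenvalue is simple. Both $\varphi$ and $\varphi'=\varphi(\eta;\hbar,-F)$ therefore have their $\Lambda$-coefficients in $\mathcal L$. At $\Lambda=0$ they reduce to the $n$-th Morse bound state.

Consider two functionals on $\mathcal L$,
$$f\mapsto[z^0]\,\tilde\varphi f,\qquad f\mapsto\int\varphi'f\,dq .$$
The integrals are Gamma functions, continued in $\eta$ when necessary. Both functionals solve the adjoint evolution equation. At order $\Lambda^j$ that equation involves the operator $\hat H|_{\Lambda=0}+\eta^2+\hbar Fj$. It is invertible on $\mathcal L$ for $j\ge1$ and has a one-dimensional cokernel for $j=0$. The functionals are thus proportional, and
$$\mathcal X(\eta)=\frac{\int\varphi'\,\Lambda z\,\varphi\,dq}{\int\varphi'\varphi\,dq}.\tag{30}$$

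Replace $\Lambda$ by $\Lambda e^{Fx}$, put $q=-\ln m+\sqrt\hbar\,\zeta$, and expand. Apart from the Gaussian and scalar factors, $\varphi$ and $\varphi'$ become series in $\Lambda$. Their coefficients are Laurent series in $\sqrt\hbar$, polynomial in $\zeta$ and $x$. The solutions $\psi_n^\pm$, re-expanded in $\Lambda$, have the same form.

The uniqueness argument of Section 5 applies at each order in $\Lambda$, so the two pairs of solutions agree up to scalar factors. Laplace's method then identifies (30) with (20). For fixed $F/\hbar$, both sides of (29) are series in $\hbar$ with coefficients polynomial in $a/\hbar$. They agree at every $a/\hbar=n+\frac12$, which proves (29).

Two properties follow.

First, $\mathcal X$ is even in $\eta$. Indeed, $\tilde\varphi=\varphi(-\eta;\hbar,-F)$, so $\mathcal X$ is invariant under $(\eta,F)\to(-\eta,-F)$. By (29) it is also even in $F$.

Second, assign weight one to $\eta,m,\hbar,F$. By (22), the coefficient of $\Lambda^j$ in $\mathcal X$ is polynomial in $m$ and has weight $2-3j$. Here $j\ge1$, so this weight is negative. Its expansion in $\hbar,F$ has coefficients that are Laurent polynomials in $\eta$. By (29) this expansion contains no negative powers of $\hbar,F$. Hence only negative powers of $\eta$ occur.

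Every coefficient of $X$ in $\Lambda,\hbar,F$ is therefore a rational function of $a$ that vanishes at infinity. The same holds for $Y=M_\hbar^{-1}X$, because $M_\hbar=1+\hbar^2\partial_a^2/24+\dots$.

Apply $\Lambda\partial_\Lambda$ to (24), with $\nu=m-a$, and use the evenness in $\eta$. The result is
$$M_\hbar M_F\,\partial_aY=2(m-a)\,\Lambda\partial_\Lambda(Z\tilde Z).\tag{31}$$
The right side and the invertible operator $M_\hbar M_F$ are both symmetric in $\hbar,F$. So $Y(a;\hbar,F)-Y(a;F,\hbar)$ is independent of $a$. Its coefficients vanish at infinity, and hence it is zero. This proves (19) for the potential (21), as a series in $\Lambda$.

It remains to pass to the cubic. Take $m=3/2$. The minimum of (21) is determined by $\Lambda=w^2(2w-3)$, where $w=1/z$ and $1<w\le3/2$. It is nondegenerate for $-1<\Lambda\le0$. Each coefficient of $Y$ in $a,\hbar,F$ is analytic in $\Lambda$ on this interval, so (19) holds for all $\tau<0$.

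As $\sigma\to0$,
$$\sigma^{-3}\big[U(-\sigma q,\sigma^2\tau)+2+e^{\sigma^2\tau}\big]\to q^3+\tau q,$$
together with all derivatives. In (16), this substitution and $x\to\sigma^{-1/2}x$ rescale $a$, $\hbar$ and $F$ by the same factor $\sigma^{5/2}$. They change $Y$ only by an overall factor and an additive function of $\tau$. The symmetry is thus preserved for every $\sigma>0$.

Each coefficient depends continuously on finitely many Taylor coefficients of the potential, so (19) holds in the limit. Together with (18) and (6), this proves Theorem 2.

**8.** To prove Theorem 3 we compare coefficients in (6). From (7), $c_{02}=1/8$ and $c_{04}=49/128$.

For real symmetric matrices, $\mathcal M_{10}$ consists of one twisted loop on a stem. It gives $c_{10}=3/\sqrt8$, in agreement with the first correction found in [2]. For $v>0$ the series (6) then contains $T^{-1/4}$, which is absent for every tritronquée law.

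For Hermitian matrices we need $c_{22}$. Replace $\varepsilon-ux$ by a general slowly varying function $\varepsilon(x)$. Let $y_0$ be the tree solution of $y_0''+y_0^2=\varepsilon(x)$, and let $\mathcal D=(-\partial_x^2-2y_0)^{-1}$. The orientable maps with $s=2$ are obtained by dressing the theta graph with trees. Their contribution to $y$ is
$$-6v^2\,\frac{\delta I}{\delta\varepsilon(0)},\qquad I=\iint\mathcal D(x,x')^3\,dx\,dx' .$$

The diagonal $w(x)=\mathcal D(x,x)$ satisfies the usual Sturm–Liouville relations
$$2ww''-w'^2+1=-8y_0w^2,\qquad\mathcal D(x,x')=\sqrt{w(x)w(x')}\,\exp\Big(-\Big|\int_x^{x'}\frac{dx''}{2w}\Big|\Big).$$
To second order in gradients, with $w_0=(64\varepsilon)^{-1/4}$, they give
$$w=w_0+w_0^3\Big(\frac{25}{32}\frac{\varepsilon'^2}{\varepsilon^2}-\frac54\frac{\varepsilon''}\varepsilon\Big),$$
$$I=\int\Big(\frac43w^4-\frac{100}{27}w^4w'^2\Big)dx=\int\Big(\frac1{48\varepsilon}-\frac{1375}{55296}\frac{\varepsilon'^2}{\varepsilon^{7/2}}\Big)dx .$$
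Varying $I$ yields $c_{20}=1/8$, as Theorem 2 requires, and $c_{22}=9625/18432$. The Hermitian Green function therefore begins
$$y\sim-\sqrt\varepsilon+\frac{u^2+v^2}{8\varepsilon^2}+\Big[\frac{49}{128}(u^4+v^4)+\frac{9625}{18432}u^2v^2\Big]\varepsilon^{-9/2}+\dots\tag{32}$$

A tritronquée law with the same second term would have squared parameter $u^2+v^2$. It would require $c_{22}=49/64$, which is false. Hence $\rho_{u,v}$ is not such a law when $uv>0$. When $uv=0$ it is one, by Theorems 1 and 2. This proves Theorem 3.

The results concern the averaged one-point density of Gaussian matrices. We have not found a closed differential equation for $y$ when $uv>0$.
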